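# Hall Conductivity of an Array of Quantum Dots with a Finite Number of Levels

Claude

*Autonomous unpublished manuscript*

**Abstract:** An infinite square array of quantum dots in a magnetic field is studied, each dot being an $N\times N$ Gaussian unitary random matrix. We prove that inside the Hall transition the zero-temperature conductivity tensor equals $N$ times its saddle point value, up to an error of order $\log^{13}(N/\eta)/N$ in units of $e^2/h$. The level broadening $\eta$ may be as small as $N\exp(-N^{1/9})$. For $\eta\ge\exp(-N^c)$ with $c<1/13$, the error is a vanishing fraction of one conductance quantum. At half a flux quantum per plaquette the Hall conductivity is evaluated for arbitrary disorder strength.

&nbsp;

We study electrons tunneling between quantum dots on a square lattice in a perpendicular magnetic field. The $N$ levels of each dot are described by the Gaussian unitary ensemble (GUE). Ziegler [1] proposed this version of Wegner's orbital model [2] for the quantum Hall transition. Using a Dirac approximation and a saddle point integration at $N=\infty$, he found the Hall conductivity per level

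$$\tfrac12+\tfrac1\pi\arcsin u,\qquad |u|<1, \tag{1}$$

where $u$ is the distance from the center of the transition in units of its half width.

For finite $N$ and weak broadening $\eta$, the validity of the saddle point is a delicate matter. Corrections from diffusion modes diverge as $\eta\to0$, and scaling theory predicts that the Hall conductivity eventually flows to an integer [3]. Saddle point conductivities have been calculated for Dirac fermions [4] and for lattice models [5], without error bounds. For a single level this approximation is known to be incomplete [6]. Rigorous work covers the limit $N\to\infty$ at fixed broadening [7], and the plateaus together with the existence of delocalized energies between them [8]. Quantum diffusion has been proved for two-dimensional block models on polynomial scales [9], and recently for random band matrices on stretched exponential scales [10]. None of these results determines the Hall conductivity in the diffusive regime. In this article it is determined to much better than $e^2/h$.

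We use the Brownian characteristic flow [11]. Closing this flow with operator norms of blocks of the Green's function is an idea of Ref. [10]. A network Laplacian with a quadratic evolution equation was used for the Anderson model in $d\ge3$ in Ref. [12]. The new ingredients are an exact equation for a non-symmetric network, which contains the Hall response, and a correlation estimate that gains a second factor $1/N$.

The Hamiltonian of the array is

$$H=H_0\otimes 1_N+\bigoplus_{x\in\mathbb Z^2}V_x,\qquad \mathbb E\,V_x^{ab}V_x^{cd}=\frac gN\,\delta^{ad}\delta^{bc}, \tag{2}$$

with independent GUE matrices $V_x$. The tunneling matrix $H_0$ is Hermitian, periodic and of finite range, and its nearest neighbor elements are nonzero. We assume that it is invariant, up to a periodic gauge transformation, under the point reflection about every site. This allows any uniform rational flux. The model of Ref. [1] is

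$$H_0=U_1+U_1^*+U_2+U_2^*+it'(U_1-U_1^*)(U_2-U_2^*)+\mu(-1)^{x_1+x_2}, \tag{3}$$

with $U_1\psi(x)=(-1)^{x_2}\psi(x_1+1,x_2)$ and $U_2\psi(x)=\psi(x_1,x_2+1)$.

Restrict $H$ to a square $\Omega$ with open boundaries. Put $z=E+i\eta$, $G=(H-z)^{-1}$ and $v_j=i[H,X_j]$, where $X_j$ is the position operator. The Kubo–Středa conductivity [13] at Fermi energy $E$, in units of $e^2/h$, is

$$\begin{aligned}\sigma_{ij}(z)&=\lim_{\Omega\uparrow\mathbb Z^2}|\Omega|^{-1}\,\mathbb E\,{\rm Tr}\,[v_iGv_jG^*+iX_jv_iG-iv_iX_jG^*]\\&=\lim_{\Omega\uparrow\mathbb Z^2}|\Omega|^{-1}\,\mathbb E\,{\rm Tr}\,[X_iX_j-X_iSX_jS^*],\qquad S=1+2i\eta G .\end{aligned} \tag{4}$$

The second line follows from $Gv_jG^*=i(X_jG^*-GX_j+2i\eta GX_jG^*)$ and its analogue for $G^*v_iG$. The Hall conductivity is $\sigma_H=(\sigma_{12}-\sigma_{21})/2$.

The saddle point equation on $\mathbb Z^2$ reads

$$m_x=M_{xx},\qquad M=(H_0-z-gm)^{-1}. \tag{5}$$

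Let $\bar\sigma_{ij}(z)$ be the second line of (4) for a single level, with $S$ replaced by

$$\bar S=1+2i\Gamma_0^{1/2}(H_0|_\Omega-z-gm)^{-1}\Gamma_0^{1/2},\qquad \Gamma_0=\eta+g\,{\rm Im}\,m .$$

Our result is the following.

*Fix $H_0$, $g>0$ and $\kappa>0$. There are constants $C$ and $N_0$ with this property. Suppose that $N\ge N_0$, $0<\eta\le1$ and $\ell:=\log(N/\eta)\le N^{1/9}$. Let $m$ be a solution of (5) which is invariant under the reflections and has ${\rm Im}\,m_x\ge\kappa$. Then the limits defining $\sigma$ and $\bar\sigma$ exist, and*

$$|\sigma_{ij}(z)-N\bar\sigma_{ij}(z)|\le C\,\ell^{13}/N,\qquad i,j=1,2. \tag{6}$$

The condition on ${\rm Im}\,m$ means that the saddle point density of states is positive. We prove (6) in five steps and then evaluate $\bar\sigma$.

We write $\langle Y\rangle=N^{-1}{\rm Tr}\,Y$ and $|Y|^2=\langle YY^*\rangle$, while $\|Y\|$ is the operator norm. The $G_{xy}$ are $N\times N$ blocks, $G_{xy}^*$ means $(G_{xy})^*$, and $G_{x\cdot}$, $G_{\cdot x}$ are block rows and columns. Functions of the site also act as diagonal matrices. The constants $c$, $C$ and those implied by $\lesssim$ do not depend on $N$ or $z$.

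The first step consists of exact equations, valid on any finite set of sites. Let $V_x(t)$, $0\le t\le1$, be matrix Brownian motions with $dV_x\,Y\,dV_x=g\langle Y\rangle dt$. The quadratic variation of $\langle dV_xY\rangle$ is $gN^{-2}|Y|^2dt$. Define

$$Z_t=z+(1-t)gm,\qquad G=(H_0+V(t)-Z_t)^{-1},\qquad \Gamma={\rm Im}\,Z_t,\qquad a={\rm Im}\,m .$$

Then $\Gamma$ is comparable to $s=s_t=\eta+1-t$, and $\int_0^1dt/s\le\ell$. We follow the quantities

$$\delta_x=\langle G_{xx}\rangle-m_x,\qquad T_{xy}=|G_{xy}|^2,\qquad A_{xy}=\langle G_{xy}G_{yx}\rangle .$$

With $dW=dV-g\delta\,dt$, Itô's formula gives $dG=-G\,dW\,G$ and

$$\begin{aligned}d\delta_x&=g(A\delta)_x\,dt-\langle(G\,dV\,G)_{xx}\rangle,\\ dT_{xy}&=g(T^2)_{xy}\,dt-2{\rm Re}\,\langle(G\,dW\,G)_{xy}G_{xy}^*\rangle,\\ dA_{xy}&=g(A^2)_{xy}\,dt-\langle(G\,dW\,G)_{xy}G_{yx}+G_{xy}(G\,dW\,G)_{yx}\rangle .\end{aligned} \tag{7}$$

The Ward identity reads

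$$G\Gamma G^*=G^*\Gamma G={\rm Im}\,G,\qquad \sum_yT_{xy}\Gamma_y=\sum_yT_{yx}\Gamma_y=b_x:=a_x+{\rm Im}\,\delta_x . \tag{8}$$

Hence $S=1+2i\Gamma^{1/2}G\Gamma^{1/2}$ is unitary, and $\mathcal C=\Gamma b-\Gamma T\Gamma$ has vanishing row and column sums. Up to a factor, $\mathcal C$ is the conductance matrix of Büttiker probes [14] attached to the dots. For real functions $f,h$,

$$4N\,f\cdot\mathcal Ch={\rm Tr}\,[fh-fShS^*],\qquad f\cdot\mathcal Cf=\tfrac12\sum_{x,y}\Gamma_x\Gamma_yT_{xy}(f_x-f_y)^2. \tag{9}$$

Thus $4N\,\mathbb E\,X_i\cdot\mathcal CX_j/|\Omega|$ interpolates between $N\bar\sigma_{ij}$ at $t=0$ and $\sigma_{ij}$ at $t=1$.

The part of $d(f\cdot\mathcal Ch)$ which is linear in $dW$ is $2{\rm Re}\sum_w\langle dW_wJ(f,h)_{ww}\rangle$, where

$$J(f,h)=Gh\Gamma G^*f\Gamma G+\tfrac i2Gfh\Gamma G=\tfrac i2\,Gh\Gamma^{1/2}S^*\Gamma^{1/2}fG . \tag{10}$$

By (8), $J(f,1)=\frac i2G^*f\Gamma G$ and $J(1,h)=\frac i2Gh\Gamma G^*$. These are anti-Hermitian, so adding constants to $f$ or $h$ does not change the $dV_w$ term. Put

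$$\alpha=\Gamma^{-1}\mathcal C^Tf,\qquad \beta=\Gamma^{-1}\mathcal Ch,\qquad j_w=\langle J(f-f_w,h-h_w)_{ww}\rangle .$$

The same two identities give

$$\langle J(f,h)_{ww}\rangle=j_w+\tfrac i2(bfh-h\alpha-f\beta)_w . \tag{11}$$

The remaining drift comes from $\dot\Gamma=-ga$ and from $gT^2$. It equals

$$-g\sum_w\big[\alpha\beta+{\rm Im}\,\delta\,(bfh-h\alpha-f\beta)\big]_w .$$

Its second part cancels against the contribution of the last term in (11). We arrive at

$$d(f\cdot\mathcal Ch)=-g\sum_w\big(\alpha_w\beta_w+2{\rm Re}\,(\delta_wj_w)\big)dt+2{\rm Re}\sum_w\langle dV_wJ(f,h)_{ww}\rangle . \tag{12}$$

No time reversal symmetry has been used. Introduce the row $R_w=(G(h-h_w)\Gamma^{1/2})_{w\cdot}$, the column $Q_w=(\Gamma^{1/2}(f-f_w)G)_{\cdot w}$, and $e_w=|R_w|^2+|Q_w|^2$. Then

$$j_w=\tfrac i2\langle R_wS^*Q_w\rangle,\qquad |j_w|\le e_w,\qquad \sum_w\Gamma_we_w=2f\cdot\mathcal Cf+2h\cdot\mathcal Ch . \tag{13}$$

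The fluctuations of the Hall response are therefore controlled by the dissipated power.

The second step concerns the flow without noise. For every $V$ we have the Combes–Thomas bound [15]

$$\|G_{xy}\|\lesssim s^{-1}e^{-cs|x-y|}. \tag{14}$$

Until the fifth step we work on a torus whose side $L$ is a multiple of all periods, with $(N/\eta)^2\le L\lesssim(N/\eta)^2$. We keep $Z_0$, redefine $m_x$ as the torus value of $M_{xx}$, where $M=(H_0-Z_0)^{-1}$, and set $Z_t=Z_0-tgm$. By (14) this changes $Z_t$ by $O(e^{-cL})$, and now $\delta=0$ at $t=0$. Let $T_0,A_0$ be the initial values of $T,A$, and put

$$\Theta=T_0(1-tgT_0)^{-1},\quad \bar A=A_0(1-tgA_0)^{-1},\quad \mathcal K=\Gamma a-\Gamma\Theta\Gamma,\quad D=g\Gamma^{-2}. \tag{15}$$

As vectors, $(1-tgT_0)\Gamma_0=\Gamma_t>0$. Therefore the Neumann series converge, $\Theta_{xy}\ge0$, and $\Theta$ obeys the sum rules (8) with $a$ in place of $b$. Differentiation gives $\dot\Theta=g\Theta^2$, $\dot{\bar A}=g\bar A^2$ and $\dot{\mathcal K}=-\mathcal KD\mathcal K$. We claim that

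$$\sum_y(\Theta_{xy}+\Theta_{yx})e^{c\sqrt s|x-y|}\lesssim\frac1s,\qquad \Theta_{xy}\lesssim\ell,\qquad \sum_y|\bar A_{xy}|\lesssim1 . \tag{16}$$

For the first bound, regard $tg\Gamma_0^{-1}T_0\Gamma_0$ as a random walk with killing probability $\Gamma_t/\Gamma_0\ge cs$. Its steps are symmetric by reflection invariance and have exponential tails by (14). Lift them symmetrically to $\mathbb Z^2$ and weight a step $y-x$ by $e^{\lambda\cdot(y-x)}$. The total weight of one step is then at most $1-cs+C|\lambda|^2$. Summing the Neumann series for $|\lambda|$ a small multiple of $\sqrt s$ gives the bound. The transpose is treated in the same way.

For the second bound, $[H_0,f]=-M^{-1}[M,f]M^{-1}$ and (9) imply $f\cdot\mathcal K_0f\gtrsim\|\nabla f\|_2^2$. Let $\psi=\Gamma_0f$ be column $y$ of $(1-tgT_0)^{-1}$. Then

$$\psi_y=\sum_x(\Gamma_0\Gamma_tf^2)_x+tg\,f\cdot\mathcal K_0f\gtrsim s\|f\|_2^2+\|\nabla f\|_2^2\gtrsim\|f\|_\infty^2/\ell ,$$

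where the last inequality follows by Fourier transformation. Hence $\|\psi\|_\infty\lesssim\ell$. In particular, the rows and columns of $\Theta$ have squared Euclidean norm $\lesssim\ell/s$.

For the third bound, (8) gives $g\sum_y|A_{0,xy}|\Gamma_{0,y}\le\Gamma_{0,x}$, and $|1-tgm_x^2|\ge1-tg|m_x|^2+2tga_x^2$. So $1-tgA_0$ is diagonally dominant with weights $\Gamma_0$ and margin $1-t+2tga_x^2\ge c$. The Cauchy–Schwarz inequality in the Neumann series also gives $|\bar A_{xy}|^2\le\Theta_{xy}\Theta_{yx}$.

On functions modulo constants we use the norm $\|f\|_{(t)}^2=f\cdot\mathcal K_tf\lesssim s\|f\|_2^2$. Test functions given at time $t$ are transported to times $r\le t$ by

$$\partial_rf^r=D_r\mathcal K_r^Tf^r,\qquad \partial_rh^r=D_r\mathcal K_rh^r .$$

Then $\mathcal K_r^Tf^r$ does not depend on $r$. By Cauchy–Schwarz, $\|\mathcal K_r^Tf^r\|_2^2\lesssim s_r\|f^r\|_{(r)}^2$. Therefore

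$$0\le\partial_r\|f^r\|_{(r)}^2=(\mathcal K_r^Tf^r)\cdot D_r(\mathcal K_r^Tf^r)\lesssim\|f^r\|_{(r)}^2/s_r . \tag{17}$$

Since $f-f^0=(\int_0^tD_r\,dr)\mathcal K_t^Tf$ and $\int_0^tD_r\,dr\lesssim1/s$, integration gives

$$\|\nabla f^0\|_2^2+s\|f-f^0\|_2^2\lesssim\|f\|_{(t)}^2 . \tag{18}$$

The same statements hold for $h$.

In the third step we show that the random flow stays close to the deterministic one. Let $Y$ be a continuous matrix martingale of dimensions at most $e^{C\ell}$, with $Y_0=0$. Suppose that $\|dY\,dY^*\|$ and $\|dY^*dY\|$ are at most $\rho\,dt$ for a deterministic function $\rho$. For every fixed $p$, with probability at least $1-e^{-p\ell}$,

$$\sup_{r\le t}\|Y_r\|\le C_p\Big(\ell\int_0^t\rho\,dr\Big)^{1/2}. \tag{19}$$

This is the matrix Freedman inequality [16]. Indeed, for the Hermitian dilation of $Y$, Itô's formula shows that $e^{-\lambda^2\int\rho/2}\,{\rm Tr}\,e^{\lambda Y}$ is a supermartingale. The maximal inequality then gives (19).

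Let $B$ be a large constant. We stop the flow when equality is first reached in one of the following bounds:

$$\begin{aligned}&{\rm(i)}&&\|G_{xy}\|\le\Lambda,&&\Lambda=B\ell^3,\\&{\rm(ii)}&&|\delta_x|\le\epsilon_1,&&\epsilon_1=B^2\ell^4/N,\\&{\rm(iii)}&&|f\cdot\mathcal Eh|\le\epsilon_2\ \text{ for }\|f\|_{(t)}=\|h\|_{(t)}=1,&&\epsilon_2=B^3\ell^5/N,\\&{\rm(iv)}&&\|\zeta\|_2\le\epsilon_3/\sqrt s,&&\epsilon_3=B^4\ell^7/N .\end{aligned} \tag{20}$$

Here $\mathcal E=\mathcal C-\mathcal K$, and $\zeta$ is any row or column of $T-\Theta$ or $A-\bar A$. All bounds are strict at $t=0$. In this step the implied constants do not depend on $B$, and $N$ is large in terms of $B$.

Before stopping, (8) gives $\|G_{x\cdot}\|^2+\|G_{\cdot x}\|^2\lesssim\Lambda/s$, and the row and column sums of $T$ are $\lesssim1/s$. Consider a disc around $x$ whose radius is a large constant times $s^{-1/2}\log N$. Inside the disc, the sums of $|T_{xy}-\Theta_{xy}|$ and $|A_{xy}-\bar A_{xy}|$ are $\lesssim\epsilon_3\log N/s$ by (iv). Outside, the sum of $\Theta_{xy}$ is $\lesssim1/(Ns)$ by (16). Since $\sum_y(T-\Theta)_{xy}\Gamma_y={\rm Im}\,\delta_x$, the sum of $T_{xy}$ outside is $\lesssim\epsilon_3\log N/s$. The same holds for columns. Using $|A_{xy}|^2\le T_{xy}T_{yx}$ and $\|G_{xy}\|^2\le NT_{xy}$ outside the disc, we obtain

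$$\sum_y|A_{xy}-\bar A_{xy}|\lesssim\frac{\epsilon_3\log N}{s},\qquad \sum_y\big(\|G_{xy}\|^2+\|G_{yx}\|^2\big)\lesssim\frac{B^4\ell^8}{s}. \tag{21}$$

As $\epsilon_3\ell\log N\to0$, it follows that $\int\|A\|_{\infty\to\infty}\,dt\lesssim1$.

Divide $[0,1]$ into $O(\ell)$ intervals on which $s$ changes by at most a factor 2. For given $t$, let $t_*$ be the right end of its interval and $s_*=s_{t_*}$. We apply (19) to the stopped martingales below, simultaneously for all sites and all $t_*$. Each bound in (20) then improves.

(i) The drift of $G_{xy}$ is $\lesssim\epsilon_1\Lambda/s$. Its variation is $dG_{xy}\,dG_{xy}^*=g\sum_wG_{xw}G_{xw}^*T_{wy}\,dt$, and similarly in the other order. Since $T_{wy}\lesssim\ell+(T-\Theta)_{wy}^2$, we can take

$$\rho\lesssim(\ell\Lambda+\Lambda^2\epsilon_3^2)/s\lesssim\ell\Lambda/s .$$

Thus $\|G_{xy}\|\lesssim1+\epsilon_1\Lambda\ell+(\ell^3\Lambda)^{1/2}\lesssim\Lambda/\sqrt B$.

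(ii) The noise in $\delta_x$ has variation rate $gN^{-2}\sum_w|G_{wx}G_{xw}|^2\lesssim\Lambda^2/(N^2s)$. Gronwall's inequality in (7) gives $|\delta_x|\lesssim\Lambda\ell/N=\epsilon_1/B$.

(iii) Take $f,h$ of unit norm at time $t_*$. Their transports have norm at most one by (17). In $d(f^r\cdot\mathcal Eh^r)$ the terms linear in $\mathcal E$ cancel. By (12), the remaining drift is

$$-f^r\cdot\mathcal ED\mathcal Eh^r-2g\,{\rm Re}\sum_w\delta_wj_w .$$

This is $\lesssim(\epsilon_2^2+\epsilon_1)/s$, by (13) and because $\|\mathcal Eh^r\|_2,\|\mathcal E^Tf^r\|_2\lesssim\epsilon_2\sqrt s$.

For fixed $h$, the noise in (12) is a linear functional $\xi\cdot f$ which vanishes on constants. By (18), its squared dual norm is $\lesssim\sum_k(\xi\cdot\varphi_k)^2$. Here $\varphi_k$ runs through two families. The first is an eigenbasis of the lattice Laplacian without the constant, normalized by $\|\nabla\varphi_k\|_2=1$, for which $\sum_k\varphi_k(x)^2\lesssim\ell$. The second consists of the coordinate vectors divided by $\sqrt s$.

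The column $F=(\Gamma^{1/2}G)_{\cdot w}$ satisfies $\|F\|^2\le\Lambda$, and its blocks have squared norm $\lesssim s\Lambda^2$. Hence $\|\sum_k\varphi_kFF^*\varphi_k\|\lesssim\ell\Lambda+\Lambda^2$. Since $S$ is unitary, (10) yields

$$\sum_k|J(\varphi_k,h-h_w)_{ww}|^2\lesssim\Lambda^2|R_w|^2 .$$

We sum over $w$ with (13), and repeat the argument with $f$ and $h$ interchanged. As the transport is a contraction, the matrix martingale has $\rho\lesssim\Lambda^2/(N^2s)$. Altogether,

$$|f^t\cdot\mathcal E_th^t|\lesssim(\epsilon_2^2+\epsilon_1)\ell+\Lambda\ell/N\lesssim\epsilon_2/B .$$

By (17) the transport from $t_*$ to $t$ has a bounded inverse, so this improves (iii).

(iv) Let $q$ be column $y$ of $T$, and let $d\nu$ be the $dW$ term of its equation in (7). The propagator $P_r=1+g(t_*-r)\Theta_{t_*}$ satisfies $\partial_rP_r=-gP_r\Theta_r$. Therefore

$$P_t(q-\Theta_{\cdot y})_t=\int_0^tP_r\big[g\Gamma^{-1}({\rm Im}\,\delta)\,q\,dr-g\Gamma^{-1}\mathcal E\Gamma^{-1}q\,dr+d\nu\big]. \tag{22}$$

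The inverse $P_t^{-1}=1-g(t_*-t)\Theta_t$ is bounded in the Euclidean norm. Moreover,

$$\|P_r\xi\|_2\lesssim\|\xi\|_2+s_r(\ell/s_*)^{1/2}\|\xi\|_1,\qquad \|q\|_2^2\lesssim\ell/s,\qquad \sum_x|(G\delta G)_{xy}|^2\lesssim\epsilon_1^2/s^3 .$$

The two sources in (22) which contain $\delta$ thus have $\|\xi\|_1\lesssim\epsilon_1s^{-2}$ and $\|\xi\|_2\lesssim\epsilon_1\Lambda s^{-3/2}$. They contribute $\lesssim\epsilon_1\Lambda/\sqrt{s_*}$.

Test the term with $\mathcal E$ against a Euclidean unit vector $\varphi$. Differentiation shows that $\Gamma_r^{-1}P_r^T\varphi$ is the transport $f^r$ of $f=\varphi/\Gamma_{t_*}$. Its norm is therefore $\lesssim s_*^{-1/2}$. Since $\|q/\Gamma_r\|_{(r)}\lesssim\sqrt\ell/s_r$, this term contributes $\lesssim\epsilon_2\ell^{3/2}/\sqrt{s_*}$.

For the noise we use

$$\sum_{x,w}|G_{wy}G_{xy}^*G_{xw}|^2\lesssim\frac{\Lambda^3}{s^2},\qquad \sum_{k,w}|G_{wy}(G^*\varphi_kG)_{yw}|^2\lesssim\frac{\Lambda^2}{s^3}\max_x\sum_k\varphi_k(x)^2 . \tag{23}$$

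Both follow from the bounds on the block rows and columns of $G$, the second for any family of real functions $\varphi_k$. The first estimate treats the identity in $P_r$. The second is applied to the rows of $g(t_*-r)\Theta_{t_*}$. We get $\int\rho\,dr\lesssim\Lambda^3/(N^2s_*)$. Hence

$$\sqrt s\,\|q-\Theta_{\cdot y}\|_2\lesssim\epsilon_1\Lambda+\epsilon_2\ell^{3/2}+(\ell\Lambda^3)^{1/2}/N\lesssim\epsilon_3/B .$$

Rows are treated by transposition.

The symmetric matrix $A$ needs no propagator. By the same estimates, the integrated $dW$ term of a column has norm $\lesssim\epsilon_3/(B\sqrt s)$. Write $A^2-\bar A^2=\bar A(A-\bar A)+(A-\bar A)A$. Its columns are bounded by $C+\|A\|_{\infty\to\infty}$ times the largest column norm of $A-\bar A$. Gronwall's inequality gives the bound $\lesssim\epsilon_3/(B\sqrt s)$ for $A-\bar A$.

For large $B$, none of the bounds can therefore be reached. Given any $p$, we can fix $B$ such that (20) and (21) hold for all $t\le1$ with probability at least $1-e^{-p\ell}$. From now on $B$ is absorbed into the constants.

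The fourth step estimates the expectation of the drift in (12). Choose the triangular waves $f(x)={\rm dist}(x_i,L\mathbb Z)$ and $h(x)={\rm dist}(x_j,L\mathbb Z)$. By (16), $\|f\|_{(t)}^2+\|h\|_{(t)}^2\lesssim L^2$. Reflection symmetry and (16) bound $\mathcal K^Tf$ and $\mathcal Kh$ by $C\sqrt s\,e^{-c\sqrt s\,n}$ at distance $n$ from the kinks. Their squared norms are thus $\lesssim L\sqrt s\lesssim\epsilon_2^2sL^2$. With (13) and (20) we find

$$\sum_we_w\lesssim L^2/s,\qquad \|\alpha\|_2^2+\|\beta\|_2^2\lesssim\epsilon_2^2L^2/s . \tag{24}$$

Bounding $\delta_wj_w$ by its absolute value would leave an error of order $\ell^5$ in (6), which is more than a conductance quantum. We use instead that $\delta$ and $j$ are almost uncorrelated.

Fix $w$, put $\tilde f=f-f_w$ and $\tilde h=h-h_w$, and apply Itô's formula to (10). Contracting the two outer Green's functions gives $g\sum_xA_{wx}\langle J(\tilde f,\tilde h)_{xx}\rangle$, which we rewrite with (11). In the cubic term, the contractions with $G^*$ together with $\dot\Gamma$ replace $\tilde f$ or $\tilde h$ by

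$$f^\sharp=g\Gamma^{-1}(\tilde f\,{\rm Im}\,\delta-\alpha),\qquad h^\sharp=g\Gamma^{-1}(\tilde h\,{\rm Im}\,\delta-\beta).$$

Including $\dot\Gamma$ in the quadratic term, we find that $dj_w$ equals $[g(Aj)_w+k_w]\,dt$ plus the first order variation in $dW$, where

$$k_w=\langle J(\tilde f,h^\sharp)_{ww}+J(f^\sharp,\tilde h)_{ww}\rangle-\frac{ig}2\sum_xA_{wx}\tilde f_x\tilde h_x\,{\rm Im}\,\delta_x . \tag{25}$$

By (8) and (24), $\sum_{w,x}T_{wx}\Gamma_x(h_x^\sharp)^2\lesssim\epsilon_2^2L^2/s^3$, and likewise for $f^\sharp$ with $T_{xw}$. The last sum in (25) is $\lesssim\epsilon_1e_w/s$. Thus (10) and Cauchy–Schwarz give $\sum_w|k_w|\lesssim\epsilon_2L^2/s^2$.

Next consider first order changes $-GYG$ of $G$ and $-G^*Y'G^*$ of $G^*$, where $Y$ is block diagonal and $Y'$ is $Y$ or $Y^*$. We vary the three factors in $j_w=\frac i2\langle R_wS^*Q_w\rangle$. At the site $x$ where $Y$ acts we write $h-h_w=(h-h_x)+\tilde h_x$, and likewise for $f$. The change of $j_w$ is then at most a constant times

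$$\frac{\|Y\|e_w}{s}+\sqrt{e_w}\,\Big(\Big|\sum_xG_{wx}Y_xR_x\Big|+\Big|\sum_xQ_xY_xG_{xw}\Big|\Big). \tag{26}$$

The drift corresponds to $Y=-g\delta$. Here $\sum_w|\sum_xG_{wx}Y_xR_x|^2\le\|GY\|^2\sum_xe_x$, and similarly for $Q$. The sum of (26) over $w$ is therefore $\lesssim\epsilon_1L^2/s^2$.

The covariation of $j_w$ with $\delta_y$ corresponds to $Y_x=Y_x'=-gN^{-2}G_{xy}G_{yx}$. By (20) and (21), uniformly in $y$,

$$\|Y\|\lesssim\frac{\ell^6}{N^2},\qquad \Big|\sum_xG_{wx}Y_xR_x\Big|^2\lesssim\frac{\ell^{14}}{N^4s}\sum_x\|G_{wx}\|^2e_x .$$

We take the maximum of (26) over $y$, sum over $w$ and use (21) once more. The result is $\lesssim\ell^{11}L^2/(N^2s^2)$.

Now let $\chi(t)=L^{-2}\sum_w\max_y|\mathbb E\,\delta_yj_w|$, so that $\chi(0)=0$. Apply the product rule to $\delta_yj_w$. In the terms $g(A\delta)_yj_w$ and $g\delta_y(Aj)_w$ we replace $A$ by the deterministic matrix $\bar A$. By (21) and (24) this costs $\lesssim\epsilon_1\ell^8/(Ns^2)$ per site. On the event where (20) fails, all integrands are bounded by $e^{C\ell}$ with $C$ independent of $p$. That event is negligible for large $p$. Collecting terms,

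$$\chi(t)\lesssim\int_0^t\chi(r)\,dr+\frac{\ell^{12}}{N^2s}.$$

Gronwall's inequality and (24) give

$$L^{-2}\sum_w|\mathbb E\,I_w|\lesssim\frac{\ell^{12}}{N^2s},\qquad I_w=\alpha_w\beta_w+2{\rm Re}\,(\delta_wj_w) . \tag{27}$$

In the fifth step we return to the infinite array. The quantity $I_w$ involves $f$ and $h$ only through $f-f_w$ and $h-h_w$. By (14) and the resolvent identity, changing the system or these Lipschitz functions beyond distance $n$ from $w$ changes $I_w$ by at most $C\eta^{-C}e^{-c\eta n}$.

Let $I_w^\infty$ be its value on $\mathbb Z^2$ for $f=X_i$ and $h=X_j$. Its expectation is periodic in $w$. In each class modulo the periods, a fixed fraction of the torus sites lies at distance at least $L/8$ from the kinks. At those sites $\mathbb E\,I_w=\pm\mathbb E\,I_w^\infty+O(\eta^{-C}e^{-c\eta L})$, which includes the effect of redefining $Z_t$. Hence (27) implies $|\mathbb E\,I_w^\infty|\lesssim\ell^{12}/(N^2s)$ for every $w$.

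Finally we integrate (12) in the open square $\Omega$, with the original $m$. At fixed $N$ and $\eta$, replacing $I_w$ by $I_w^\infty$ gives an error proportional to the perimeter. The limit defining $\bar\sigma$ exists, as shown next. So the limit (4) exists as well, and

$$\sigma_{ij}-N\bar\sigma_{ij}=-4Ng\int_0^1\overline{\mathbb E\,I_w^\infty}\;dt ,$$

where the bar denotes the average over a unit cell. Since $\int_0^1dt/s\le\ell$, this proves (6).

We turn to the evaluation of $\bar\sigma$. Multiply $H_0-{\rm Re}\,Z_0$ by a parameter $\lambda\in[0,1]$. At $\lambda=0$ the matrix $\bar S$ is diagonal and the trace in (4) vanishes. Put $\partial_j=-i[X_j,\cdot\,]$, $\omega_j=(\partial_j\bar S)\bar S^*$ and $\omega_\lambda=(\partial_\lambda\bar S)\bar S^*$. Unitarity gives

$$\partial_\lambda{\rm Tr}\,[X_iX_j-X_i\bar SX_j\bar S^*]={\rm Tr}\,[\omega_\lambda\,\partial_i\omega_j].$$

The right side is local by (14), so the limit per site exists. Let $\mathcal T$ be the trace per site. Using $\partial_1\omega_2-\partial_2\omega_1=[\omega_1,\omega_2]$ for the Hall part and (9) for the diagonal part, we obtain

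$$\bar\sigma_H=\frac12\int_0^1\mathcal T\big(\omega_\lambda[\omega_1,\omega_2]\big)\,d\lambda,\qquad \bar\sigma_{11}=\frac12\,\mathcal T\big(\partial_1\bar S\,\partial_1\bar S^*\big). \tag{28}$$

The Hall conductivity per level is thus the Wess–Zumino integral of the saddle point scattering matrix.

For the model (3), Fourier transformation represents $U_j$ by $e^{ik_j}\tau_j$ and $(-1)^{x_1+x_2}$ by $\tau_3$, with Pauli matrices $\tau_j$. Then $\partial_j=\partial/\partial k_j$ and $\mathcal T=\frac12\int_k{\rm tr}$, where $\int_k$ is the average over $[0,2\pi]^2$. At $z=0$ we put $gm_x=i\gamma+(\mu-\tilde\mu)(-1)^{x_1+x_2}$. This gives $M=(d\cdot\tau-i\gamma)^{-1}$ with

$$d=(2\cos k_1,\ 2\cos k_2,\ \tilde\mu+4t'\sin k_1\sin k_2),$$

and (5) becomes

$$g\int_k\frac1{|d|^2+\gamma^2}=1,\qquad \mu=\tilde\mu+g\int_k\frac{d_3}{|d|^2+\gamma^2}. \tag{29}$$

A solution with $\gamma>0$ exists whenever $g\int_k|d|^{-2}>1$. For every $g$ this holds near $\tilde\mu=\pm4t'$. The linearization $1-gA_0$ of (5) is invertible by the diagonal dominance shown above. The solution therefore continues analytically to small $z$, where it satisfies the hypothesis of (6), and $\bar\sigma(z)=\bar\sigma(0)+O(|z|)$.

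With $n=d/|d|$ and $\vartheta=\arctan(|d|/\gamma)$ we have $\bar S=-\exp(-2i\vartheta\,n\cdot\tau)$. Along the path in $\lambda$,

$${\rm tr}\,\big(\omega_\lambda[\omega_1,\omega_2]\big)=-8\sin^2(2\vartheta)\;\partial_\lambda\vartheta\;\,n\cdot(\partial_1n\times\partial_2n).$$

Inserting this in (28) and (6) gives, for $E=0$ and $Ne^{-N^{1/9}}\le\eta\le N^{-2}$,

$$\sigma_H=-N\int_k\Big(\vartheta-\frac{\sin4\vartheta}4\Big)\,n\cdot(\partial_1n\times\partial_2n)+O(\ell^{13}/N), \tag{30}$$

$$\sigma_{11}=2N\gamma^2\int_k\frac{|\partial_1d|^2}{(|d|^2+\gamma^2)^2}+O(\ell^{13}/N). \tag{31}$$

To compare with (1), we let $g\to0$ in the coefficients of $N$, at fixed $t'<0$. Write $\tilde\mu-4t'=\Delta\sin\theta$ and $\gamma=\Delta\cos\theta$. There are two Dirac points, $k=\pm(\pi/2,-\pi/2)$. The first integral in (29) equals $(4\pi)^{-1}\log(1/\Delta)+{\rm const}+o(1)$. Hence $\Delta=\Delta_0(1+o(1))$, with $\Delta_0\propto e^{-4\pi/g}$ independent of $\theta$. The second equation gives $\mu=\mu_c+2\Delta\sin\theta+O(g\Delta)$, with $\mu_c$ independent of $\theta$. Thus $u=(\mu-\mu_c)/(2\Delta_0)$ tends to $\sin\theta$.

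The two Dirac points contribute to $\bar\sigma_H$ the amount

$$\frac{\tan\theta}\pi\int_{|\theta|}^{\pi/2}\Big(\vartheta-\frac{\sin4\vartheta}4\Big)\frac{d\vartheta}{\sin^2\vartheta}=\frac{\theta+\sin\theta\cos\theta}\pi .$$

The rest of the zone contributes a constant. It is fixed by $\bar\sigma_H=0$ at $\theta=-\pi/2$, where $d_3<0$ everywhere. Consequently

$$\bar\sigma_H\to\frac12+\frac1\pi\Big(\arcsin u+u\sqrt{1-u^2}\Big),\qquad \bar\sigma_{11}\to\frac{1-u^2}\pi . \tag{32}$$

For $t'>0$ the Hall conductivity per level is lower by one. Expressions of this type are known from the self-consistent Born approximation for Dirac fermions [4]. The term $u\sqrt{1-u^2}/\pi$ is absent from (1), which was derived from a response formula without mixed retarded and advanced Green's functions. It doubles the slope at the center of the transition, and it changes the exponent at the edges from $1/2$ to $3/2$.

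*Conclusions.* The Hall conductivity of an infinite array of dots with finitely many levels has been determined inside the transition, with a rigorous error bound and without a Dirac approximation. For $\exp(-N^c)\le\eta\le1$ and $c<1/13$ it follows a smooth curve to within $o(e^2/h)$. The intermediate integer plateaus predicted by scaling theory can therefore appear only at still smaller broadening.

The estimate does not cover the edges of the transition, where ${\rm Im}\,m\to0$, nor the limit $\eta\to0$ at fixed $N$. The exponents $1/9$ and $13$ have not been optimized.
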